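\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathbb V}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\be}{\boldsymbol e}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Deconfined monopoles in the ice model and macroscopic loops\\ on the body-centred cubic lattice, $d\ge3$, via a transfer matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that monopoles in the ice model on the body-centred cubic lattice are deconfined in every dimension $d\ge3$: the entropy cost of two opposite violations of the ice rule is bounded, uniformly in their positions and in the volume. We also prove that the correlations between arrows do not decay faster than the dipolar law $r^{-d}$. Both properties belong to the predicted Coulomb phase of three-dimensional ice models, and to our knowledge neither had been proved on any three-dimensional lattice. They follow from a more general theorem on loops which cover every edge exactly once and carry an integer weight $N$. For $N=2$ in all dimensions $d\ge3$, and for $2\le N\le d^2/3$ when $d$ is large, any two edges lie on the same loop with uniformly positive probability. The proof rests on an infrared bound, obtained from an intertwining relation for the transfer matrix at zero transverse frequency.
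\end{abstract}

\section{Introduction}

We study the ice model together with a model of fully packed loops which contains it as a special case.

An ice configuration on a graph with even degrees is an orientation of the edges with as many arrows entering each vertex as leaving it. The ice model is the uniform measure on these configurations. It goes back to Pauling \cite{Pauling}. On the square lattice its entropy was computed by Lieb \cite{Lieb}, and the associated height function is known to have logarithmically diverging variance \cite{CPST,DHLRR}.

In three dimensions there is neither a height function nor an exact solution. The entropy is known from series \cite{Nagle} and bounded by general inequalities \cite{Schrijver}, but the theory of correlations is heuristic. It treats the arrows as a Gaussian divergence-free field and predicts a \emph{Coulomb phase} \cite{YA,HFB,IGMS,Henley}. In this phase the correlations between arrows decay like those of dipoles, as $r^{-d}$. Moreover \emph{monopoles}, the vertices where the ice rule is violated, are \emph{deconfined}: two opposite monopoles can be taken arbitrarily far apart at a bounded cost in entropy. This picture underlies the description of spin ice in terms of magnetic monopoles \cite{CMS}. The analogous statement for monomers in the dimer model on $\Z^d$ was proved by Salmhofer and Seiler \cite{SS} for $d\ge4$, in the language of lattice gauge theory, and by Taggi \cite{Taggi} for $d\ge3$; see also \cite{KTW}. We are not aware of a proof for the ice model on any lattice of dimension three or more.

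Our first result, Theorem~\ref{thm:monopoles}, proves deconfinement on the body-centred cubic (bcc) lattice for every $d\ge3$. This lattice has the steps $(\pm1,\dots,\pm1)$, so that for $d=2$ the model is Lieb's square ice. Our second result, Theorem~\ref{thm:arrows}, gives a lower bound of the predicted order on the fluctuations of the flux, and excludes decay faster than $r^{-d}$. The proof uses the geometry of the bcc lattice. It does not cover the diamond lattice, which is the one relevant to pyrochlore spin ice, or the simple cubic lattice. We also do not prove a matching upper bound on the arrow correlations.

These results come from a loop model. At every vertex the incident edges are split into pairs, which decomposes the edge set into loops, and each loop receives a weight $N$. The case $N=2$ is equivalent to ice, and $N=1$ is a version of the Lorentz mirror model \cite{KS}, which we do not treat. Three-dimensional models of this kind are expected to have loops of length comparable to the volume \cite{JHM,Nahum}. Macroscopic loops have been obtained from infrared bounds for quantum spin systems \cite{Ueltschi} and for loop soups in which an edge can be traversed several times \cite{QT}. Here each edge is traversed exactly once. Theorems~\ref{thm:loops} and~\ref{thm:positivity} establish macroscopic loops under this constraint.

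The obstacle is visible in the spin representation of the model, whose weight is $\prod_{x\sim y}\sigma_x\cdot\sigma_y$ with unit vectors $\sigma_x\in\mathbb R^N$. The kernel $\sigma\cdot\sigma'$ changes sign and has finite rank. The Gaussian domination of Fr\"ohlich, Simon and Spencer \cite{FSS} does not apply to it, and neither does the recent extension in \cite{Han}.

Our starting point is the argument used for three-dimensional dimers in the corrected version of \cite[Section~5.2]{Taggi}, a relative of the transfer matrix argument in \cite{FSS}. There a monomer is created by a local operator $b$ which intertwines with the transfer matrix, $bW=Wb^*$, and the constant in the infrared bound is the expectation of $[b,b^*]$. For ice we have no such relation for a single defect. We show that on the bcc lattice it holds for the \emph{sum} of the defects over a layer, and that the commutator is still local. This controls the Fourier modes on the coordinate axes, and monotonicity controls the others.

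\section{Definitions and main results}

Throughout, $d\ge3$, $L\ge4$ is even, $m:=2^{d-1}$, and $\T_L:=(\Z/L\Z)^d$ has origin $o$. The \emph{bcc torus} has vertex set
\[
\V_L:=\{x\in\T_L:\ x_1,\dots,x_d\text{ have the same parity}\},
\]
and $x,y$ are adjacent if $y-x\in\{-1,1\}^d$. There are $L^d/m$ vertices, each of degree $2m$. For every $z\in\T_L$ exactly two corners of the cube $z+\{0,1\}^d$ are vertices, and they are adjacent. We give the edge between them the label $z$. \emph{This identifies the set of edges with $\T_L$.} The edges $z$ and $z+\be_i$ share a vertex, where $\be_1,\dots,\be_d$ are the coordinate vectors. Constants $c,C>0$ depend only on $d$ and on the parameter $N$ below, unless stated otherwise.

\paragraph{The ice model.}
Let $\mathcal I$ be the set of orientations of the edges in which every vertex has out-degree $m$. For distinct vertices $x,y$, let $\mathcal I(x,y)$ be the set of orientations with out-degree $m+1$ at $x$, $m-1$ at $y$, and $m$ elsewhere. The \emph{monopole correlation} is
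\[
\Xi_L(x,y):=\frac{|\mathcal I(x,y)|}{|\mathcal I|}.
\]

\begin{theorem}\label{thm:monopoles}
Let $d\ge3$. There is $c>0$ such that $\Xi_L(x,y)\ge c$ for all even $L\ge4$ and all distinct $x,y\in\V_L$. Moreover,
\[
\liminf_{L\to\infty}\ \frac1{|\V_L|}\sum_{y\in\V_L\setminus\{o\}}\Xi_L(o,y)
\]
is larger than $1/8$ when $d=3$, and is at least $1-O(d^{-2})$ as $d\to\infty$.
\end{theorem}

Call the last coordinate the height, and put $\alpha_e=1$ or $-1$ according as the arrow on $e$ points up or down. Let $V^{\rm e}$ be the set of points of $(\Z/L\Z)^{d-1}$ with even coordinates. For $v\in V^{\rm e}$, the flux $\ell_v$ is the sum of $\alpha_e$ over the $m$ edges which join $(v,0)$ to height one. Writing $\mathbf E_L$ for the uniform average over $\mathcal I$, define
\[
S_L(q):=\frac1{|V^{\rm e}|}\,\mathbf E_L\Big|\sum_{v\in V^{\rm e}}e^{iq\cdot v}\ell_v\Big|^2,\qquad q\in\tfrac{2\pi}L\Z^{d-1}.
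\]
The Gaussian theory predicts that $S_L(q)$ is of order $|q|$ for small $q\neq0$.

\begin{theorem}\label{thm:arrows}
Let $d\ge3$. There is $c>0$ such that, for all large even $L$ and all $q$ with $|q|_\infty\le\pi/2$,
\begin{equation}\label{eq:flux}
S_L(q)\ge c\,|q|.
\end{equation}
If $\mu$ is any local limit point, as $L\to\infty$, of the uniform measures on $\mathcal I$, then
\begin{equation}\label{eq:dipolar}
\limsup_{|e-f|\to\infty}\ |e-f|^d\,|\mu(\alpha_e\alpha_f)|>0.
\end{equation}
\end{theorem}

\paragraph{The loop model.}
A configuration $\omega$ specifies, at every vertex, a partition of the $2m$ incident edges into $m$ pairs, which we call \emph{passages}. Following the passages splits the edge set into closed unoriented trails, the \emph{loops} of $\omega$. Let $\mathcal L(\omega)$ be their number. For an integer $N\ge2$ let
\[
\PP_{L,N}(\omega):=\frac{N^{\mathcal L(\omega)}}{Z_{L,N}},\qquad Z_{L,N}:=\sum_\omega N^{\mathcal L(\omega)}.
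\]
We write $\gamma_e$ for the loop containing the edge $e$, $|\gamma_e|$ for its number of edges, and $e\lr f$ if $\gamma_e=\gamma_f$. Put $s(\theta):=2(1-\cos\theta)$ and
\begin{equation}\label{eq:constants}
K_{d,N}:=\frac{4N}{N+2}\Big(1+\frac N{2^d}\Big),\qquad
I_d:=\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}\frac{\mathrm dk}{s(|k|_\infty)},
\end{equation}
\[
\mathcal N_d:=\{N\in\Z:\ N\ge2,\ K_{d,N}I_d<1\}\cup\{2\}.
\]
In the appendix we check that
\begin{equation}\label{eq:Id}
I_d\le I_3=\frac{6\ln2}{\pi^2}<0.4214,\qquad 4I_d\le1+\frac{\pi^2}{2(d-1)(d-2)}.
\end{equation}
Hence $K_{d,2}I_d<1$ for every $d\ge4$, and for large $d$ the set $\mathcal N_d$ contains all integers in $[2,d^2/3]$. Only the pair $(d,N)=(3,2)$ needs a separate estimate.

\begin{theorem}\label{thm:loops}
Let $d\ge3$ and $N\in\mathcal N_d$. There is $c>0$ such that $\PP_{L,N}(|\gamma_e|\ge cL^d)\ge c$ for all even $L\ge4$ and all edges $e$.
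\end{theorem}

\paragraph{Uniform positivity.}
The three theorems above will be deduced from the next one and from the infrared bound behind it. Define the two-point function and its average by
\[
G_{L,N}(z):=\frac1{L^d}\sum_{w\in\T_L}\PP_{L,N}(w\lr w+z),\qquad
A_{L,N}:=\frac1{L^d}\sum_{z\in\T_L}G_{L,N}(z).
\]

\begin{theorem}\label{thm:positivity}
Let $d\ge3$ and $N\in\mathcal N_d$. Then
\begin{equation}\label{eq:average}
\liminf_{L\to\infty}A_{L,N}\ \ge\
\begin{cases}0.104&\text{if }(d,N)=(3,2),\\ 1-K_{d,N}I_d&\text{otherwise.}\end{cases}
\end{equation}
Moreover, there is $c>0$ such that, for all even $L\ge4$ and all edges $e,f$,
\begin{equation}\label{eq:pointwise}
\PP_{L,N}(e\lr f)\ge c.
\end{equation}
\end{theorem}

Lemma~\ref{lem:local} gives the upper bound $A_{L,N}\le\frac2{N+2}+\frac1m$. So for fixed $N$ and large $d$, all limit points of $A_{L,N}$ equal $\frac2{N+2}+O(d^{-2})$. The leading term agrees with the prediction that the loop lengths follow the Poisson--Dirichlet law of parameter $N/2$ \cite{Nahum}.

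\section{Proof description}

The main task is to prove \eqref{eq:average}. We first bound the Fourier transform of $G_{L,N}$ on the coordinate axes, then extend the bound to all frequencies and sum it. The subscripts $L,N$ are omitted from now on, and $K:=K_{d,N}$.

The bcc torus is invariant under permutations of the coordinates, under translations by elements of $\V_L$, and under the reflections $x_i\mapsto2j-x_i$, $j\in\Z$. The reflections act on edge labels by $z_i\mapsto2j-1-z_i$, so they generate a group which is transitive on edges. It follows that $G$ is invariant under permutations and sign changes of the coordinates, and that $\PP(w\lr w+\be_i)=G(\be_1)$ for all $w$ and $i$. For $k\in\T_L^*:=\frac{2\pi}L\Z^d\cap(-\pi,\pi]^d$ we have
\begin{equation}\label{eq:positive}
\widehat G(k):=\sum_{z\in\T_L}e^{-ik\cdot z}G(z)=\frac1{L^d}\,\E\sum_\gamma\Big|\sum_{z\in\gamma}e^{ik\cdot z}\Big|^2\ge0,
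\qquad \widehat G(o)=\E|\gamma_e|=L^dA,
\end{equation}
where $\gamma$ runs over the loops.

\subsection{Description of part I: the Key Inequality}

\begin{theorem}[Key Inequality]\label{thm:key}
For every integer $N\ge2$, every $i$, and every $\theta\neq0$ with $\theta\be_i\in\T_L^*$,
\[
\widehat G(\theta\be_i)\le\frac K{s(\theta)}.
\]
\end{theorem}

This is proved in Section~\ref{sec:key}. We colour the loops and cut the torus into horizontal layers of edges. No edge of the bcc lattice is horizontal, so consecutive layers interact only at vertices, and a vertex sees only how many edges of each colour reach it from each side. These counts determine the total number of edges of each colour in a layer. That total can therefore be read either from the vertices below the layer or from those above it. This gives the intertwining relation.

\subsection{Description of part II: the infrared bound}

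In Section~\ref{sec:infrared} we show that $\widehat G(k)$ is non-increasing in each $|k_i|$. Together with Theorem~\ref{thm:key}, this gives $\widehat G(k)\le K/s(|k|_\infty)$. We insert this bound into one of two identities.

\begin{lemma}\label{lem:sumrules}
With $D(k):=\frac1d\sum_i\cos k_i$,
\[
A=1-\frac1{L^d}\sum_{k\neq o}\widehat G(k),\qquad
A=G(\be_1)-\frac1{L^d}\sum_{k\neq o}D(k)\widehat G(k).
\]
\end{lemma}

\begin{proof}
The first identity is Fourier inversion at $o$, where $G(o)=1$. The second is the average of Fourier inversion over the points $\pm\be_i$.
\end{proof}

The second identity is the sum rule of Kennedy, Lieb and Shastry \cite{KLS}, also used in \cite{SS,Taggi}. We need it only in dimension three.

\subsection{From loops to ice: proof of Theorem~\ref{thm:monopoles}}

The correspondence between ice configurations and loops of weight two is classical \cite{LV}. We use the following version with defects.

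\begin{lemma}\label{lem:iceloops}
For distinct vertices $x,y$,
\[
\Xi_L(x,y)=\frac1{2(m+1)^2}\sum_{e\ni x}\sum_{f\ni y}\PP_{L,2}(e\lr f).
\]
\end{lemma}

\begin{proof}
Given an element of $\mathcal I$, there are $m!$ ways at each vertex to pair incoming with outgoing edges. The result is a configuration $\omega$ together with an orientation of each loop. Hence $|\mathcal I|\,(m!)^{|\V_L|}=Z_{L,2}$.

Given an element of $\mathcal I(x,y)$, do the same, except that one passage at $x$ consists of two outgoing edges and one passage at $y$ of two incoming edges. At each of these two vertices there are $\binom{m+1}2(m-1)!=\frac{m+1}2\,m!$ choices. Conversely, fix $\omega$, a passage at $x$ and a passage at $y$. If the two passages lie on the same loop, there are $2^{\mathcal L(\omega)-1}$ orientations of this kind. Otherwise there are none, because an oriented cycle has as many sources as sinks. Thus
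\[
|\mathcal I(x,y)|\,(m!)^{|\V_L|}\Big(\frac{m+1}2\Big)^2=\frac12\sum_\omega2^{\mathcal L(\omega)}\,n_{x,y}(\omega),
\]
where $n_{x,y}$ counts the pairs formed by a passage at $x$ and a passage at $y$ on the same loop. Finally, $4n_{x,y}=\sum_{e\ni x}\sum_{f\ni y}\mathbf 1_{\{e\lr f\}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monopoles} given Theorem~\ref{thm:positivity}]
The pointwise bound follows from Lemma~\ref{lem:iceloops} and \eqref{eq:pointwise}. Summing the lemma over $y$ gives
\[
\frac1{|\V_L|}\sum_{y\neq o}\Xi_L(o,y)=\frac{2m^2}{(m+1)^2}\,A_{L,2}+O(L^{-d}).
\]
For $d=3$ the prefactor is $32/25$, and $\frac{32}{25}\cdot0.104>\frac18$. For large $d$, \eqref{eq:Id} gives $1-K_{d,2}I_d\ge\frac12-O(d^{-2})$.
\end{proof}

\section*{Notation}
\begin{center}
\begin{tabular}{ll}
$\V_L$, $\T_L$ & vertices and edge labels of the bcc torus\\
$2m=2^d$ & degree of a vertex\\
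$Y$ & labels of the edges in one layer\\
$V^{\rm e}$, $V^{\rm o}$ & horizontal positions of the vertices at even and odd heights\\
$\phi_e$ & colour field, with covariance $\PP(e\lr f)$\\
$W$, $\varrho$ & transfer matrix, and the density matrix $W^L/\Tr W^L$\\
$b$ & operator which inserts the sum of $\phi$ over a layer\\
$F_q(t)$ & Fourier transform of $G$ in the horizontal directions\\
$s(\theta)$ & $2(1-\cos\theta)$
\end{tabular}
\end{center}

\section{Derivation of the Key Inequality}\label{sec:key}

\subsection{Colours and layers}

Give each loop an independent uniform colour in $\{1,\dots,N\}$, and let $\chi(e)$ be the colour of $e$. Fix a real diagonal matrix $T=\operatorname{diag}(T_1,\dots,T_N)$ with $\Tr T=0$ and $\Tr T^2=N$, which is possible because $N\ge2$. Then $\phi_e:=T_{\chi(e)}$ satisfies
\begin{equation}\label{eq:cov}
\E[\phi_e\phi_f]=\PP(e\lr f)\qquad\text{for all edges }e,f.
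\end{equation}
The probability of a colouring $\chi$ is proportional to the number of $\omega$ all of whose passages are monochromatic. Let $\mathrm d\sigma$ be the uniform probability measure on the unit sphere of $\mathbb R^N$. By Wick's formula and polar coordinates, $\int\sigma_{j_1}\cdots\sigma_{j_{2m}}\dd\sigma$ equals the number of monochromatic pairings of $j_1,\dots,j_{2m}$, divided by $N(N+2)\cdots(N+2m-2)$. Hence, as in \cite{MR},
\begin{equation}\label{eq:colourlaw}
\PP(\chi)\ \propto\ \prod_{x\in\V_L}\int\prod_{e\ni x}\sigma_{\chi(e)}\dd\sigma .
\end{equation}

Write edge labels as $(y,t)$ with $y\in Y:=(\Z/L\Z)^{d-1}$, and let $\chi_t:=\chi(\cdot,t)$ be the colouring of \emph{layer} $t$. The set $Y$ labels the edges of the $(d-1)$-dimensional bcc torus. That graph is bipartite and $m$-regular, and its two vertex classes $V^{\rm e},V^{\rm o}$ have cardinality $n:=L^{d-1}/m$. The vertices of $\V_L$ at height $t$ are the points $(v,t)$ with $v$ in the class of the parity of $t$. The edges at $(v,t)$ are $(y,t-1)$ and $(y,t)$ with $y\ni v$.

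Let $\mathcal K:=\bigotimes_{y\in Y}\mathbb C^N$, with orthonormal basis indexed by the colourings $\eta$ of $Y$. Let $\mathcal P$ be the space of complex homogeneous polynomials of degree $m$ on $\mathbb R^N$, with the scalar product of $L^2(\mathrm d\sigma)$, and let $\mathcal H:=\bigotimes_{v\in V^{\rm e}}\mathcal P$. Define a linear map $\cE:\mathcal K\to\mathcal H$ on the basis by
\[
\cE\eta:=\prod_{v\in V^{\rm e}}\prod_{y\ni v}\sigma_{v,\eta(y)} .
\]
The point reflection $v\mapsto(1,\dots,1)-v$ exchanges $V^{\rm e}$ and $V^{\rm o}$, and acts on $Y$ by $y\mapsto-y$. Let $J$ be the corresponding permutation of the tensor factors of $\mathcal K$, so that $J=J^*=J^{-1}$. The \emph{transfer matrix} is the self-adjoint operator
\[
W:=\cE J\cE^*\qquad\text{on }\mathcal H.
\]

\begin{lemma}\label{lem:trace}
Let $O_0,\dots,O_{L-1}$ be functions of a colouring of $Y$, viewed as diagonal operators on $\mathcal K$. Then
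\[
\E\prod_{t=0}^{L-1}O_t(\chi_t)=\frac{\Tr(W_0W_1\cdots W_{L-1})}{\Tr W^L},\qquad
W_t:=\begin{cases}\cE O_tJ\cE^*&t\text{ even},\\ \cE JO_t\cE^*&t\text{ odd}.\end{cases}
\]
\end{lemma}

\begin{proof}
Put $R:=\cE^*\cE$. The factors in \eqref{eq:colourlaw} at height $t$ multiply to the entry $(\chi_{t-1},\chi_t)$ of $R$ if $t$ is even, and of $JRJ$ if $t$ is odd. The unnormalised expectation is therefore
\[
\Tr\big(R\,O_0\,JRJ\,O_1\,R\,O_2\cdots JRJ\,O_{L-1}\big).
\]
Substitute $R=\cE^*\cE$ and move the first $\cE^*$ to the end of the trace. Taking all $O_t=1$ identifies the normalisation as $\Tr W^L>0$.
\end{proof}

Since $L$ is even, $\varrho:=W^L/\Tr W^L$ is a density matrix. For real $h$ on $Y$, let $\Phi^h$ be the diagonal operator with entries $\Phi^h(\eta):=\sum_yh(y)T_{\eta(y)}$. For $q\in\frac{2\pi}L\Z^{d-1}$ define
\[
F_q(t):=\sum_{y\in Y}e^{-iq\cdot y}G((y,t)),\qquad\text{so that}\qquad
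\widehat G(q,\theta)=\sum_{t=0}^{L-1}e^{-i\theta t}F_q(t).
\]
Let $\Phi^{\rm c}$ and $\Phi^{\rm s}$ correspond to $h(y)=\cos(q\cdot y)$ and $h(y)=\sin(q\cdot y)$. Since $G((y,t))$ is even in $y$, \eqref{eq:cov} gives
\begin{equation}\label{eq:Fq}
L^{d-1}F_q(t)=\frac1L\sum_{u=0}^{L-1}\E\big[\Phi^{\rm c}(\chi_u)\Phi^{\rm c}(\chi_{u+t})+\Phi^{\rm s}(\chi_u)\Phi^{\rm s}(\chi_{u+t})\big].
\end{equation}

\subsection{The intertwining relation}

Let $\partial:=\sum_jT_j\sigma_j\,\partial/\partial\sigma_j$. This operator preserves $\mathcal P$. Let $b_v$ be its action on the factor $v$ of $\mathcal H$, and put $b:=\sum_{v\in V^{\rm e}}b_v$.

\begin{lemma}\label{lem:intertwine}
We have $bW=Wb^*$. For $0\le t\le L-1$,
\begin{equation}\label{eq:F0}
L^{d-1}F_0(t)=\frac{\Tr(bW^tbW^{L-t})}{\Tr W^L}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi:=\Phi^h$ with $h\equiv1$. The operator $\partial$ multiplies $\sigma_{j_1}\cdots\sigma_{j_m}$ by $T_{j_1}+\dots+T_{j_m}$, and each $y\in Y$ has exactly one endpoint in $V^{\rm e}$. Hence $b\cE=\cE\Phi$. Since $\Phi$ commutes with $J$, the operator $bW=\cE\Phi J\cE^*$ is self-adjoint, which is the first claim. By Lemma~\ref{lem:trace}, inserting $\Phi$ or $\Phi^2$ in any layer replaces one factor $W$ by $bW$ or $b^2W$. Thus \eqref{eq:F0} follows from \eqref{eq:Fq}.
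\end{proof}

\subsection{The commutator}

\begin{lemma}\label{lem:commutator}
We have $\Tr\big(\varrho\,(bb^*-b^*b)\big)\le KL^{d-1}$.
\end{lemma}

\begin{proof}
Operators on different tensor factors commute, so $[b,b^*]=\sum_v[b_v,b_v^*]$. We first bound one term as a quadratic form on $\mathcal P$.

Put $\tau(\sigma):=\sigma\cdot T\sigma$. The vector field $T\sigma$ is divergence-free. For a homogeneous polynomial $P$ of degree $l$, the divergence theorem applied to $P\,T\sigma$ on the unit ball therefore gives
\begin{equation}\label{eq:div}
\int\partial P\dd\sigma=(N+l)\int\tau P\dd\sigma .
\end{equation}
Let $\nu:=N+2m$. Applied to products of two elements of $\mathcal P$, \eqref{eq:div} shows that $b_v^*g$ is the orthogonal projection onto $\mathcal P$ of $\nu\tau g-\partial g$. Hence
\[
\|b_v^*g\|^2-\|b_vg\|^2\le\|\nu\tau g-\partial g\|^2-\|\partial g\|^2
=\nu^2\int\tau^2|g|^2\dd\sigma-\nu\int\tau\,\partial|g|^2\dd\sigma .
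\]
Since $\partial\tau=2|T\sigma|^2$, identity \eqref{eq:div} with $P=\tau|g|^2$ gives
\[
\int\tau\,\partial|g|^2\dd\sigma=\int\big((\nu+2)\tau^2-2|T\sigma|^2\big)|g|^2\dd\sigma .
\]
Therefore
\begin{equation}\label{eq:form}
\langle g,[b_v,b_v^*]g\rangle\le2\nu\int\big(|T\sigma|^2-\tau^2\big)|g|^2\dd\sigma .
\end{equation}

The group $O(N)$ acts unitarily on $\mathcal K$ and on $\mathcal H$, simultaneously on all factors. The map $\cE$ intertwines the two actions and $J$ commutes with the first, so $\varrho$ is invariant. Write the partial trace of $\varrho$ onto the factor $v$ as $\sum_jp_j|g_j\rangle\langle g_j|$, with $p_j\ge0$. The function $\sum_jp_j|g_j(\sigma)|^2$ is the diagonal of its integral kernel. It is thus $O(N)$-invariant with integral one, and so equals one on the sphere. Using $\int|T\sigma|^2\dd\sigma=1$ and $\int\tau^2\dd\sigma=\frac2{N+2}$, we obtain from \eqref{eq:form}
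\[
\Tr\big(\varrho\,[b_v,b_v^*]\big)\le\frac{2N(N+2m)}{N+2}=mK.
\]
Summing over the $L^{d-1}/m$ vertices $v$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}

This step follows \cite[Section~5.2]{Taggi}, except that $W$ need not be invertible here.

\begin{proof}
By symmetry we may take $i=d$. Choose an orthonormal eigenbasis of $W$ with eigenvalues $|\lambda_1|\ge|\lambda_2|\ge\cdots$, and let $b_{jl}$ be the entries of $b$ in this basis. For $j<l$ with $\lambda_j\ne0$, put
\[
r_{jl}:=\frac{\lambda_l}{\lambda_j}\in[-1,1],\qquad a_{jl}:=\frac{\lambda_j^L\,|b_{jl}|^2}{L^{d-1}\Tr W^L}\ge0.
\]
The sums below run over these pairs. The relation $bW=Wb^*$ reads $\overline{b_{lj}}=r_{jl}b_{jl}$. Expand \eqref{eq:F0} using $\Tr(bW^tbW^{L-t})=\sum b_{jl}b_{lj}\lambda_l^t\lambda_j^{L-t}$, taken over all ordered pairs. Terms with two zero eigenvalues vanish, and the diagonal terms do not depend on $t$. Thus
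\[
F_0(t)=\text{const}+\sum_{j<l}a_{jl}\big(r_{jl}^{t+1}+r_{jl}^{L-t+1}\big),\qquad 0\le t\le L-1.
\]
In the same basis, the pair $\{j,l\}$ contributes $(\lambda_j^L-\lambda_l^L)(|b_{jl}|^2-|b_{lj}|^2)$ to $\Tr(W^L[b,b^*])$. Lemma~\ref{lem:commutator} therefore says that
\begin{equation}\label{eq:mass}
\sum_{j<l}a_{jl}(1-r_{jl}^L)(1-r_{jl}^2)\le K.
\end{equation}
For $|r|<1$, summing geometric series and using $e^{i\theta L}=1$ gives
\[
\sum_{t=0}^{L-1}e^{-i\theta t}\big(r^{t+1}+r^{L-t+1}\big)
=\frac{r\,(1-r^L)(1-r^2)}{(1-r)^2+r\,s(\theta)}\le\frac{(1-r^L)(1-r^2)}{s(\theta)}.
\]
The denominator in the middle equals $|1-re^{i\theta}|^2>0$, so the inequality holds for both signs of $r$. By continuity, the inequality between the outer expressions extends to $r=\pm1$. The constant in $F_0$ does not contribute at $\theta\neq0$, and \eqref{eq:mass} completes the proof.
\end{proof}

\section{The infrared bound}\label{sec:infrared}

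For ferromagnets it is known that a spectral representation makes the Fourier transform of the two-point function monotone; see \cite{ADC}. We need a version of this for the edge field.

\begin{proposition}\label{prop:monotone}
On $\T_L^*$, the function $\widehat G(k)$ is non-increasing in each $|k_i|$.
\end{proposition}

\begin{proof}
Take $i=d$ and fix $q$. The operator $J$ commutes with $\Phi^{\rm c}$ and anticommutes with $\Phi^{\rm s}$. Hence
\[
B_{\rm c}:=\cE\Phi^{\rm c}J\cE^*,\qquad B_{\rm s}:=i\,\cE\Phi^{\rm s}J\cE^*
\]
are self-adjoint. In Lemma~\ref{lem:trace}, inserting $\Phi^{\rm c}$ in layer $u$ replaces $W$ by $B_{\rm c}$, and inserting $\Phi^{\rm s}$ replaces it by $-i(-1)^uB_{\rm s}$. For $1\le t\le L-1$, \eqref{eq:Fq} becomes
\[
L^{d-1}F_q(t)=\frac{\Tr(B_{\rm c}W^{t-1}B_{\rm c}W^{L-t-1})+(-1)^{t-1}\Tr(B_{\rm s}W^{t-1}B_{\rm s}W^{L-t-1})}{\Tr W^L}.
\]
For self-adjoint $B$,
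\[
\Tr(BW^{t-1}BW^{L-t-1})=\frac12\sum_{j,l}|B_{jl}|^2\big(\lambda_l^{t-1}\lambda_j^{L-t-1}+\lambda_j^{t-1}\lambda_l^{L-t-1}\big).
\]
Terms with $\lambda_j=\lambda_l=0$ vanish. From each other term we factor out the even power $L-2$ of the eigenvalue of larger modulus. What remains is a non-negative multiple of $r^{t-1}+r^{L-t-1}$, with $r\in[-1,1]$ and $0^0=1$. Multiplication by $(-1)^{t-1}$ only changes $r$ into $-r$.

It follows that $\widehat G(q,\theta)-F_q(0)$ is a non-negative combination of the functions
\[
\psi_r(\theta):=\sum_{t=1}^{L-1}e^{-i\theta t}\big(r^{t-1}+r^{L-t-1}\big).
\]
For $|r|<1$ and $e^{i\theta L}=1$,
\[
\psi_r(\theta)=2\,\frac{(1+r^L)\cos\theta-r-r^{L-1}}{1-2r\cos\theta+r^2}.
\]
The derivative of this expression with respect to $\cos\theta$ is $2(1-r^2)(1-r^L)/(1-2r\cos\theta+r^2)^2\ge0$. So $\psi_r$ is non-increasing in $|\theta|$. By continuity in $r$, the same holds for $r=\pm1$.
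\end{proof}

\begin{theorem}[Infrared bound]\label{thm:infrared}
For every integer $N\ge2$ and every $k\in\T_L^*\setminus\{o\}$,
\[
0\le\widehat G(k)\le\frac K{s(|k|_\infty)}.
\]
\end{theorem}

\begin{proof}
The lower bound is \eqref{eq:positive}. Keep a coordinate of $k$ of largest modulus and set the others to zero. By Proposition~\ref{prop:monotone} this does not decrease $\widehat G$, and Theorem~\ref{thm:key} applies to the resulting point.
\end{proof}

The upper bound is at most $C|k|^{-2}$. Its sum over $0<|k|<\delta$, divided by $L^d$, is therefore at most $C\delta^{d-2}$ for every $L$. Consequently the Riemann sums below converge to the corresponding integrals.

\subsection{Long-range order in dimensions $d>3$}

The first identity of Lemma~\ref{lem:sumrules} and Theorem~\ref{thm:infrared} give
\[
\liminf_{L\to\infty}A_{L,N}\ge1-K_{d,N}I_d.
\]
This proves \eqref{eq:average} for $(d,N)\neq(3,2)$.

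\subsection{Long-range order in dimension three}

Here $K_{3,2}=5/2$, and $K_{3,2}I_3$ is slightly larger than one. We use the second identity of Lemma~\ref{lem:sumrules}, which requires a lower bound on $G(\be_1)$.

\begin{lemma}\label{lem:local}
For every integer $N\ge2$,
\[
G(\be_1)\ge\frac1{2m-1}\Big(1+\frac{4(m-1)}{N+2}\Big),\qquad A\le\frac2{N+2}+\frac1m .
\]
\end{lemma}

\begin{proof}
Fix four edges at a vertex $x$. Condition on the event that they form two passages at $x$, and on all other passages. The four edges are then the ends of two open trails. One of the three pairings closes these trails into two loops, and the other two join them into one. The weights are proportional to $N^2,N,N$, so the two passages lie on the same loop with conditional probability $\frac2{N+2}$.

Let $n_x(\gamma)$ be the number of passages of $\gamma$ at $x$. Every configuration has $\binom m2$ pairs of passages at $x$. Summing over the sets of four edges therefore gives
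\begin{equation}\label{eq:passages}
\E\sum_\gamma n_x(\gamma)^2=m+\frac{2m(m-1)}{N+2}.
\end{equation}
Since $|\gamma|=\sum_xn_x(\gamma)$, we have $|\gamma|^2\le|\V_L|\sum_xn_x(\gamma)^2$. Together with $L^{2d}A=\E\sum_\gamma|\gamma|^2$ and $|\V_L|=L^d/m$, this yields the bound on $A$.

By \eqref{eq:passages}, the sum of $\PP(e\lr f)$ over the $2m(2m-1)$ ordered pairs of distinct edges at $x$ equals $2m+\frac{8m(m-1)}{N+2}$. It remains to show that each term is at most $G(\be_1)$. This is a site-monotonicity property in the spirit of \cite{LT}. For real $h$ put $B:=\cE\Phi^hJ\cE^*$. Lemma~\ref{lem:trace} gives
\[
\E\big[\Phi^h(\chi_0)\Phi^h(\chi_{L-1})\big]=\frac{\Tr(BW^{L-2}B^*)}{\Tr W^L}\ge0.
\]
The matrix $\PP\big((y,-1)\lr(y',0)\big)$, $y,y'\in Y$, is symmetric by reflection invariance, and hence positive semidefinite. Its diagonal entries equal $G(\be_1)$, so all its entries are at most $G(\be_1)$. Two distinct edges at $x$ lie on opposite sides of a coordinate hyperplane through $x$, so a symmetry of the torus maps them to a pair of this form.
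\end{proof}

For $(d,N)=(3,2)$ the lemma gives $G(\be_1)\ge4/7$. In the appendix we show that
\begin{equation}\label{eq:Dplus}
\frac1{(2\pi)^3}\int_{[-\pi,\pi]^3}\frac{\max\{D(k),0\}}{s(|k|_\infty)}\dd k
\le\frac23I_3-\frac16+\frac1{4(1+\sqrt6)}<0.1868.
\end{equation}
In the second identity of Lemma~\ref{lem:sumrules}, use the lower bound of Theorem~\ref{thm:infrared} where $D(k)<0$ and the upper bound elsewhere. We obtain
\[
\liminf_{L\to\infty}A_{L,2}\ge\frac47-\frac52\cdot0.1868>0.104,
\]
which completes the proof of \eqref{eq:average}.

\section{Proof of Theorems \ref{thm:arrows}, \ref{thm:loops} and \ref{thm:positivity}}

In this section $|q|$ denotes the distance from $q$ to $2\pi\Z^{d-1}$. If $|q|\neq0$ then $|q|\ge2\pi/L$, and Theorem~\ref{thm:infrared} gives
\begin{equation}\label{eq:Fbound}
|F_q(t)|\le\frac1L\sum_\theta\widehat G(q,\theta)\le\frac CL\sum_\theta\frac1{|q|^2+\theta^2}\le\frac C{|q|}.
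\end{equation}

\begin{proof}[Proof of \eqref{eq:pointwise} in Theorem~\ref{thm:positivity}]
We first show that $G(z)$ is close to $A$ far from the origin. Represent coordinates in $(-L/2,L/2]$. By symmetry we may assume that $z=(y,t)$ with $t=|z|_\infty\ge1$.

Let $|q|\neq0$. By Proposition~\ref{prop:monotone}, $\widehat G(q,\cdot)$ is a combination of indicator functions of intervals, with non-negative coefficients of total mass $\widehat G(q,0)$. The sum of $e^{i\theta t}$ over an interval has modulus at most $1/\sin(\pi t/L)\le L/(2t)$. Hence $|F_q(t)|\le\widehat G(q,0)/(2t)\le Ct^{-1}|q|^{-2}$. Taking the geometric mean with \eqref{eq:Fbound}, we get $|F_q(t)|\le Ct^{-1/2}|q|^{-3/2}$. Since $d-1>3/2$, Fourier inversion gives
\begin{equation}\label{eq:decay}
|G(z)-A|\le\frac1{L^d}\sum_{\theta\neq0}\frac K{s(\theta)}+\frac1{L^{d-1}}\sum_{q\neq0}|F_q(t)|\le CL^{2-d}+Ct^{-1/2}\le C|z|_\infty^{-1/2}.
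\end{equation}

Next, let $f,f'$ be distinct edges at a vertex $x$, and suppose that $e\lr f$ but not $e\lr f'$. Exchanging the partners of $f$ and $f'$ at $x$ merges their loops. This operation is injective, divides the weight by $N$, and produces a configuration with $e\lr f'$. Therefore
\[
\PP(e\lr f)\le(N+1)\,\PP(e\lr f').
\]
Iterating this from $\PP(w\lr w)=1$ gives $\PP(w\lr w+z)\ge(N+1)^{-|z|_1}$. Moreover $\PP(w\lr w+z)$ depends on $w$ only modulo $2\Z^d$, and moving $w$ by a unit vector changes it by a factor of at most $(N+1)^2$. Thus
\begin{equation}\label{eq:compare}
\PP(w\lr w+z)\ge\max\big\{(N+1)^{-|z|_1},\ (N+1)^{-2d}\,G(z)\big\}.
\end{equation}
By \eqref{eq:average} and \eqref{eq:decay}, there is $r_0$ such that $G(z)\ge c$ whenever $|z|_\infty\ge r_0$; note that this condition forces $L\ge2r_0$. For such $z$ we use the second bound in \eqref{eq:compare}, and for all other $z$ the first.
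\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loops}]
By \eqref{eq:pointwise}, the variable $|\gamma_e|/L^d\in[0,1]$ has mean at least $c$. It is therefore at least $c/2$ with probability at least $c/2$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:flux} in Theorem~\ref{thm:arrows}]
We use an uncertainty relation, as Pitaevskii and Stringari \cite{PS} did for Bose systems. Let $N=2$, write $\sigma_v=(\cos\vartheta_v,\sin\vartheta_v)$, and regard $\mathcal H$ as a space of trigonometric polynomials in the angles $\vartheta_v$. For an operator $O$ on trigonometric polynomials put $\langle O\rangle:=\Tr(\varrho O)$, with $\varrho$ extended by zero on the orthogonal complement of $\mathcal H$. Let $\Lambda_v:=-i\,\partial/\partial\vartheta_v$, and let $u_v$ be multiplication by $e^{2i\vartheta_v}$.

In each factor of $\mathcal K$ take the orthonormal basis $(1,\pm i)/\sqrt2$, and interpret the sign as the arrow variable $\alpha_y$. The map $\cE$ sends the basis vector $\alpha$ to $\prod_v2^{-m/2}\exp(i\vartheta_v\sum_{y\ni v}\alpha_y)$. Up to a constant factor, the entries of $R=\cE^*\cE$ and $JRJ$ in this basis are thus the indicators of the ice rule at even and odd heights. The trace $\Tr(OW^L)$ is obtained from $\Tr\big((R\,JRJ)^{L/2}\big)$ by replacing the factor $R$ at height zero with $\cE^*O\cE$. Hence
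\[
\langle\Lambda_v\Lambda_{v'}\rangle=\mathbf E_L[\ell_v\ell_{v'}]\quad\text{for all }v,v',\qquad
\langle u_v\overline{u_{v'}}\rangle=\Xi_L\big((v,0),(v',0)\big)\quad\text{for }v\neq v'.
\]
Here we used that $\Xi_L$ is symmetric, by reversal of all arrows.

Let $0<|q|_\infty\le\pi/2$, and put $\Lambda(q):=\sum_ve^{-iq\cdot v}\Lambda_v$ and $U(q):=\sum_ve^{iq\cdot v}u_v$. Recall that $n=|V^{\rm e}|$. From $[\Lambda_v,u_v]=2u_v$ and $[\Lambda_v,\overline{u_v}]=-2\overline{u_v}$ we get
\[
\big[\Lambda(q),\,U(q)\overline{U(0)}\big]=2|U(0)|^2-2|U(q)|^2 .
\]
Both operators in the commutator are normal, and $|U(0)|\le n$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:uncertainty}
\langle|U(0)|^2\rangle-\langle|U(q)|^2\rangle\le\big(nS_L(q)\big)^{1/2}\,n\,\langle|U(q)|^2\rangle^{1/2}.
\end{equation}

By Theorem~\ref{thm:monopoles}, $\langle|U(0)|^2\rangle\ge cn^2$. By Lemma~\ref{lem:iceloops} and \eqref{eq:cov},
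\[
\langle|U(q)|^2\rangle\le n+\E\Big|\sum_{t\in\{-1,0\}}\sum_{y\in Y}e^{iq\cdot v(y)}\phi_{(y,t)}\Big|^2,
\]
where $v(y)$ is the endpoint of $y$ in $V^{\rm e}$. The vector $v(y)-y$ depends only on $y$ modulo $2$. So $e^{iq\cdot v(y)}$ is a combination, with coefficients of modulus at most one, of the waves $e^{iq'\cdot y}$ with $q'\in q+\{0,\pi\}^{d-1}$. All of these satisfy $|q'|\ge|q|$. The layers have the same law by reflection symmetry, so
\[
\E\Big|\sum_ye^{iq'\cdot y}\phi_{(y,t)}\Big|^2=L^{d-1}F_{q'}(0).
\]
By \eqref{eq:Fbound}, $\langle|U(q)|^2\rangle\le Cn/|q|\le CnL$. This is $o(n^2)$ because $d\ge3$. For large $L$, \eqref{eq:uncertainty} now gives $cn^2\le Cn^2(S_L(q)/|q|)^{1/2}$, which is \eqref{eq:flux}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:dipolar} in Theorem~\ref{thm:arrows}]
Suppose instead that $\mu(\alpha_e\alpha_f)=o(|e-f|^{-d})$. In this proof constants may depend on $\mu$. The function $\Gamma(v):=\mu(\ell_0\ell_v)$ is then summable on $2\Z^{d-1}$, so $S(q):=\sum_v\Gamma(v)\cos(q\cdot v)$ is continuous. The measures $n^{-1}\sum_qS_L(q)\delta_q$ on $(\mathbb R/\pi\Z)^{d-1}$ have bounded mass. Along the sequence defining $\mu$, their Fourier coefficients converge to $\Gamma$. They therefore converge weakly to $\pi^{1-d}S(q)\,\mathrm dq$, and \eqref{eq:flux} implies $S(q)\ge c|q|$ near the origin.

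We claim that $S(0)=0$. For even $t$, let $\Psi_t$ be the sum of $\alpha_e$ over the edges of layer $t$ whose lower endpoint has horizontal position in $[0,2\rho)^{d-1}$, where $\rho$ is a positive integer. Fix an even $H>0$, and sum the ice rule over the vertices in $[0,2\rho)^{d-1}\times[1,H]$. This expresses $\Psi_0-\Psi_H$ as a signed sum of $O(H\rho^{d-2})$ arrow variables from the layers $0,\dots,H$. The correlations are summable within these layers, so
\[
\mu\big((\Psi_0-\Psi_H)^2\big)=O_H(\rho^{d-2})\qquad\text{as }\rho\to\infty.
\]
On the other hand, $\mu(\Psi_0^2)=\mu(\Psi_H^2)=(S(0)+o(1))\rho^{d-1}$, while the assumed decay gives $|\mu(\Psi_0\Psi_H)|\le C\rho^{d-1}/H$. Thus $0\le S(0)\le C/H$ for every $H$, which proves the claim.

Since $\Gamma(v)=o(|v|^{-d})$ on a lattice of dimension $d-1$, it follows that
\[
S(q)\le\sum_v|\Gamma(v)|\min\{2,|q|^2|v|^2\}=o(|q|)\qquad\text{as }q\to0.
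\]
This contradicts $S(q)\ge c|q|$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of \eqref{eq:Id} and \eqref{eq:Dplus}]
Let $k$ be uniform on $[-\pi,\pi]^d$, with expectation $\mathrm E$, and let $\Theta:=|k|_\infty$. Then $\Theta$ has density $d\,\theta^{d-1}/\pi^d$ on $[0,\pi]$, and $I_d=\mathrm E[1/s(\Theta)]$. Since $\Theta$ increases stochastically with $d$, we have $I_d\le I_3$. Integration by parts and the classical integral $\int_0^{\pi/2}t\cot t\dd t=\frac\pi2\ln2$ give
\begin{equation}\label{eq:integral}
\int_0^\pi\frac{\theta^2}{s(\theta)}\dd\theta=\int_0^\pi\theta\cot\frac\theta2\dd\theta=2\pi\ln2 ,
\end{equation}
so $I_3=6\ln2/\pi^2$. Next, $4/s(\theta)=1+\cot^2(\theta/2)$ and $\cot(\theta/2)\le\pi(\pi-\theta)/(2\theta)$. Hence
\[
4I_d\le1+\frac{\pi^2d}4\int_0^1u^{d-3}(1-u)^2\dd u=1+\frac{\pi^2}{2(d-1)(d-2)}.
\]

Now let $d=3$. Given $\Theta$, the two smaller values of $|k_i|$ are uniform on $[0,\Theta]$, so $\mathrm E[D\mid\Theta]=\frac13(\cos\Theta+2\sin\Theta/\Theta)$. We have $\mathrm E[\cos\Theta/s(\Theta)]=I_3-\frac12$. Also $\sin\theta/s(\theta)=\frac12\cot(\theta/2)$, so \eqref{eq:integral} gives $\mathrm E[\sin\Theta/(\Theta s(\Theta))]=I_3/2$. Thus
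\[
\mathrm E\frac D{s(\Theta)}=\frac23I_3-\frac16 .
\]
Where $D<0$ we have $s(\Theta)\ge2(1+|D|)$. The law of $D$ is symmetric and $\mathrm E|D|\le(\mathrm ED^2)^{1/2}=6^{-1/2}$. By Jensen's inequality,
\[
\mathrm E\frac{\max\{-D,0\}}{s(\Theta)}\le\frac14\,\mathrm E\frac{|D|}{1+|D|}\le\frac1{4(1+\sqrt6)}.
\]
Adding the last two displays proves \eqref{eq:Dplus}, since their right-hand sides are less than $0.1143$ and $0.0725$ respectively.
\end{proof}

\end{document}
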